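# Every entire convex solution to the mean curvature flow is a limit flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which ancient solutions occur as blow-up limits of mean convex flows in smooth Riemannian manifolds: every entire convex solution does. Our flows start from ellipsoids in $\mathbf R^{n+1}$, in smooth metrics arbitrarily $C^\infty$-close to the Euclidean one. The noncompact solutions, among them the non-rotationally symmetric translating solutions of X.-J. Wang, occur even for flows which stay smooth until they shrink to a point. For $n\ge3$ the construction also shows that, in such metrics, the intrinsic diameter can tend to infinity at the first singular time, and that a point moving with the flow need not have a limit.

## 1. Introduction

The blow-up analysis of a mean convex flow raises two problems. One is to list the ancient solutions which might appear in the limit, and the other is to decide which of them do appear. The first has recently been solved. In this paper we solve the second, for flows in smooth Riemannian manifolds.

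We use the level set formulation, with the sign convention of Wang [29]. Let $n\ge2$, let $g$ be a metric on $\mathbf R^{n+1}$, and let $\Omega$ be a bounded, smooth, strictly mean convex domain. If the mean curvature flow of $\partial\Omega$ vanishes in finite time, it is given by $M_t=\{u=-t\}$, where $u$ is the viscosity solution [15, 26] of
$$\mathcal L_g[u]:=|\nabla u|\,\operatorname{div}\frac{\nabla u}{|\nabla u|}=1\ \text{ in }\Omega,\qquad u=\text{const}\ \text{ on }\partial\Omega. \tag{1.1}$$
For the Euclidean metric $g_0$ we write $\mathcal L$ for $\mathcal L_g$.

An *entire convex solution* is a convex function $v$ on $\mathbf R^{n+1}$ with $\mathcal L[v]=1$. We call it compact or noncompact according as its level sets are. By [29, Theorem 1.3] there is an integer $0\le k\le n-1$ such that, after a rotation depending on $\varepsilon$, the function $\varepsilon^2v(X/\varepsilon)$ converges locally uniformly as $\varepsilon\to0$ to
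$$\eta(X)=\frac{|y|^2}{2(n-k)},\qquad X=(x,y)\in\mathbf R^k\times\mathbf R^{n+1-k}.\tag{1.2}$$
We denote by $\mathcal S_k$ the class of such $v$. The class $\mathcal S_0$ consists of the shrinking spheres. We say that $v$ is a *limit flow* of $u$ at $P$ if
$$\varepsilon_j^{-2}\big(u(P_j+\varepsilon_jX)-c_j\big)\to v(X)$$
locally uniformly, for some $P_j\to P$, $\varepsilon_j\to0$ and $c_j\in\mathbf R$, in coordinates orthonormal at $P$.

By work of Huisken–Sinestrari [25], White [30], Wang [29], Haslhofer–Kleiner [19] and Haslhofer–Hershkovits [18], every nonflat limit flow of a compact mean convex flow in a Riemannian manifold is an entire convex solution. Wang discovered that for $n\ge3$ such a solution may translate without being rotationally symmetric; see also [21]. After many contributions, including [1, 5, 9], these solutions were classified in all dimensions by Bamler and Lai [3]; see also [7, 17]. Up to Euclidean factors they are the spheres, the bowls, the families of ancient ovals, and the families of non-rotationally symmetric translating solutions.

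Spheres and cylinders are limit flows, and so is the bowl [2]. Wang raised the questions whether every entire convex solution is a limit of a mean convex flow, and whether a non-rotationally symmetric one can be [29, §2.2 and §6]. He expected that only rotationally symmetric solutions occur at an isolated singularity. Whether ovals occur is the question of self-similarity of limit flows studied in [8].

Throughout the paper $\mathcal U$ denotes an arbitrary neighborhood $\{g:\|g-g_0\|_{C^m(\mathbf R^{n+1})}<1/m\}$ of the Euclidean metric. All metrics we construct are smooth, and are Euclidean outside a compact subset of $\Omega$.

**Theorem 1.1.** *Let $1\le k\le n-1$. There exist $g\in\mathcal U$ and an ellipsoid $\Omega$ such that the flow of $\partial\Omega$ is smooth and mean convex until it shrinks to a point $P$, and every noncompact $v\in\mathcal S_k$ is, up to an orthogonal transformation, a limit flow at $P$.*

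**Theorem 1.2.** *Let $1\le k\le n-1$. There exist $g\in\mathcal U$, an ellipsoid $\Omega$, and a singular point $P$ of the flow of $\partial\Omega$, such that every $v\in\mathcal S_k$ is, up to an orthogonal transformation, a limit flow at $P$.*

Combining Theorem 1.2 with the results quoted above, we get

**Corollary 1.1.** *The nonflat limit flows of compact mean convex flows in smooth Riemannian $(n+1)$-manifolds are exactly the entire convex solutions in $\mathbf R^{n+1}$.*

The word "noncompact" cannot be dropped from Theorem 1.1, because a compact oval as limit flow forces spherical singularities to accumulate at $P$; compare [8].

Both theorems come from a construction which turns a function on $\mathbf R^k$ into a flow.

**Theorem 1.3.** *Let $1\le k\le n-1$. Let $f\in C^\infty(\mathbf R^k)$ equal $|x|^2$ outside a compact set, and suppose that*
$$|D^2f|\le C_\delta|Df|^{1-\delta}\qquad\text{for every }\delta\in(0,1).\tag{1.3}$$
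*Put $Z=\{Df=0\}$. Then there exist $\tau>0$, $g\in\mathcal U$, an ellipsoid $\Omega\supset Z\times\{0\}$, and a solution $u$ of (1.1), rotationally symmetric in $y$, with the following properties.*

*(i) Outside $Z\times\{0\}$, $u$ is smooth and $Du\ne0$.*

*(ii) If $P=(p,0)$ with $p\in Z$, then $u=\tau f(p)+\eta+O(|X-P|^q)$ for every $q$.*

*(iii) The angle between $Du(x,0)$ and $(Df(x),0)$ tends to zero as $x\to Z$.*

The bounded diameter conjecture [14, Conjecture 1.1] states that the intrinsic diameter of a closed embedded flow remains bounded up to the first singular time. It was proved for two-convex flows by Gianniotis–Haslhofer [16], and for surfaces in $\mathbf R^3$ by Huang–Jiang [22]. Colding and Minicozzi [12] conjectured that the trajectories of a mean convex flow have finite length and a limiting direction, and proved this when $u$ is $C^2$. Neither conjecture survives a small smooth change of the metric.

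**Corollary 1.2.** *Let $n\ge3$. Each of the following occurs for some $g\in\mathcal U$ and some flow of an ellipsoid which is smooth and mean convex until its extinction.*

*(i) The flow collapses onto $Z\times\{0\}$, where $Z\subset\mathbf R^2$ is any given nondegenerate continuum with connected complement. If $Z$ is an arc of infinite length, the intrinsic diameter of $M_t$ tends to infinity.*

*(ii) Some point moving with the flow has no limit at the extinction time.*

Wang's questions and these two conjectures were posed in Euclidean space, and we do not decide them there. Our metrics are not analytic. The results show that a proof of rotational symmetry, or of either conjecture, must use some property of $g_0$ which is lost under $C^\infty$-small perturbation.

The idea of absorbing the errors of a construction into a smooth metric is taken from Simon [27], who used it for stable minimal hypersurfaces. The closest work is that of Tsiamis [28]. He realized every closed subset of $\mathbf R^k\times\{0\}$ as the first singular set of an ancient mean convex flow in a nearly Euclidean metric. Here we must control the flow not only at the singular set, but also in the fast moving tips around it.

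A smooth metric can absorb an error at curvature scale $r$ if the error is smaller than every power of $r$. An oval of size $\varepsilon$, however, is only logarithmically close to the cylinder at unit scale, so it cannot be glued in directly. Our main estimate is a localized comparison principle (Lemma 2.4). Where the mean curvature is at least $1/R$, a change of the initial hypersurface at distance $CR\Lambda^2$ changes $u$ by at most $e^{-\Lambda}$, whatever singularities lie in between. This lets us restart the Euclidean flow on a sequence of thinner and thinner tubes, and join consecutive flows with negligible error. Applied to $u$ and its translates, the same estimate gives lower bounds for $|Du|$, which exclude unwanted singularities.

Section 2 contains the estimates for the level set equation. Theorem 1.3 is proved in Section 3, and Theorems 1.1 and 1.2 in Section 4. In Section 5 we prove Corollary 1.2, discuss blow-up rates, and state two questions.

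## 2. Estimates for the level set equation

Put $N=n+1$, and let $B_r$ be the ball of radius $r$ about the origin of $\mathbf R^N$. We have
$$\mathcal L[u]=\Delta u-D^2u(\nu,\nu),\qquad \nu=Du/|Du|.$$
A *solution* means a viscosity solution of $\mathcal L[u]=1$. Where the gradient of a test function vanishes, the viscosity inequality is required for some unit vector $\nu$.

### 2.1. Change of the metric

We call a continuous function $u$ *admissible* if every point has a neighborhood of one of two kinds. In the first kind $u$ is a solution, and we put $g[u]=g_0$. In the second kind $u$ is smooth, $Du\ne0$ and $\mathcal L[u]>0$, and we put
$$g[u]=g_0+(\mathcal L[u]-1)\,\nu\otimes\nu.\tag{2.1}$$
The definitions agree on overlaps, so $g[u]$ is a smooth metric.

**Lemma 2.1.** *If $u$ is admissible and $g=g[u]$, then $\mathcal L_g[u]=1$.*

*Proof.* In a neighborhood of the second kind let $a=\mathcal L[u]$. With respect to $g$, the volume density is $\sqrt a$, the unit normal is $\nu/\sqrt a$, and $|\nabla u|=|Du|/\sqrt a$. Hence $\mathcal L_g[u]=a^{-1}|Du|\operatorname{div}_{g_0}\nu=1$. $\square$

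### 2.2. Derivative estimates

A mean convex hypersurface is *$\alpha$-noncollapsed* if at each point it has interior and exterior tangent balls of radius $\alpha/H$. We use the following known result.

**Proposition 2.1.** *Let $u$ be either an entire convex solution, or the solution with $u=h$ on the boundary of a bounded, smooth, $\alpha$-noncollapsed domain. Then $u$ is $C^{1,1}$, it is smooth where $Du\neq0$, and*
$$|D^lu|\le C_l|Du|^{2-l},\qquad l\ge2.\tag{2.2}$$
*In the first case (2.2) holds wherever $Du\ne0$, with $C_l=C_l(n)$. In the second case it holds wherever $0<|Du|^2\le A(h-u)$, with $C_l=C_l(n,\alpha,A)$.*

Since $H=1/|Du|$, (2.2) is the curvature estimate of Haslhofer and Kleiner [19, Theorems 1.5 and 1.8]. For the regularity statement see also [11]. Entire convex solutions are noncollapsed by [4, 6], with $\alpha=1$ by [20]. Their critical set is empty or an affine subspace of codimension at least two [29, §2.3].

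For a $C^{1,1}$ function $\varphi$ we consider the condition
$$N\|D^2\varphi\|\le A,\qquad \Delta\varphi-D^2\varphi(\xi,\xi)\ge A^{-1}\quad\text{a.e., for all unit vectors }\xi.\tag{2.3}$$
It does not involve $D\varphi$, so it is stable under $C^2$-small perturbations even near critical points.

**Lemma 2.2.** *Every entire convex solution satisfies (2.3), with $A$ depending only on $n$.*

*Proof.* The upper bound is (2.2). Suppose there is no uniform lower bound. After translating and rescaling, we find entire convex solutions $v_j$ with $v_j(0)=0$ and $|Dv_j(0)|=1$, such that the $n$ smallest eigenvalues of $D^2v_j(0)$ tend to zero. By (2.2), a subsequence converges to an entire convex solution $v$, smoothly near $0$, and $D^2v(0)$ has rank at most one.

The level set through $0$ therefore has $n-1$ vanishing principal curvatures there. By the strong maximum principle for the second fundamental form [25, 30], the flow splits off $\mathbf R^{n-1}$, so $v$ is a function of two variables. By [29, Theorem 3.1], it equals $|y-y_0|^2/2$ up to a constant, with $y\in\mathbf R^2$. This function has Hessian of rank two, a contradiction. $\square$

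**Lemma 2.3.** *Let $h>0$. Let $\varphi\in C^{1,1}(\mathbf R^N)$ satisfy (2.3) and $\varphi\ge-Ah$, and let $\varphi\to\infty$ at infinity. Then there is a function $z$ on $\mathbf R^N$ which is a solution in $\{\varphi<h\}$ and satisfies*
$$A^{-1}(h-\varphi)_+\le h-z\le A(h-\varphi)_+,\qquad |Dz|\le C\sqrt h.\tag{2.4}$$
*In $\{z<3h/4\}$ it is $C^{1,1}$, it is smooth where $Dz\ne0$, and*
$$|D^2z|\le C,\qquad |D^lz|\le C_l|Dz|^{2-l}\quad(l\ge3).\tag{2.5}$$
*The constants depend only on $n$, $A$ and $l$.*

*Proof.* Suppose first that $\varphi$ is smooth and $h$ is a regular value. On $\Omega=\{\varphi<h\}$ we have
$$|D\varphi|^2\le2A(\varphi-\inf\varphi)\le Ch.$$
By Taylor's formula, $\partial\Omega$ has interior and exterior tangent balls of radius $|D\varphi|/A$. Its mean curvature is at least $1/(A|D\varphi|)$. So it is $A^{-2}$-noncollapsed.

Let $z$ be the solution in $\Omega$ with boundary value $h$ [15, §7], extended by $h$. Comparison with multiples of $\varphi-h$ gives the first part of (2.4). Thus $h-z\le C\sqrt h\operatorname{dist}(\cdot,\partial\Omega)$, and comparison of $z$ with its translates gives the gradient bound. Now (2.5) follows from Proposition 2.1.

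In general, mollify $\varphi$, which preserves (2.3), and replace $h$ by nearby regular values. The estimates are uniform and pass to a subsequential limit. $\square$

### 2.3. A localized comparison principle

In the next lemma the two solutions are not assumed to be ordered on the boundary of the ball.

**Lemma 2.4.** *There are constants $C_1,\Lambda_0$, depending only on $n$, with the following property. Let $0<R\le1$ and $\Lambda\ge\Lambda_0$, and let $B$ be the closed ball of radius $C_1R\Lambda^2$ about $X_0$. Let $z,w:B\to[t-R^2,t]$ be $R$-Lipschitz functions, each of which is a solution where it is less than $t$. If $\{w<t\}\subset\{z<t\}$, then*
$$z(X_0)\le w(X_0)+e^{-\Lambda}.$$

*Proof.* Let $r=C_0R\Lambda$, where $C_0=C_0(n)$ is large.

*Claim.* Let $e^{-\Lambda}\le M\le R^2$. If $z-w\le M$ on a closed ball of radius $r$ contained in $B$, then $z-w\le M/2$ at its center.

Starting from $M=R^2$ and applying the claim at most $2\Lambda$ times, we obtain the lemma with $C_1=2C_0$.

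To prove the claim, let the center be $0$ and suppose that $z(0)-w(0)>M/2$. Put
$$\rho=\frac M{16R},\qquad q=\Lambda+2\le 2\Lambda,\qquad \Phi(W)=R\rho\,(|W|/\rho)^q.$$
Let $(X,Y)$ be a maximum point on $\overline B_r\times\overline B_r$ of
$$\Psi(X,Y)=z(X)-w(Y)-\Phi(X-Y)-4M|X|^2/r^2,$$
and write $W=X-Y$. From $\Psi(X,Y)\ge\Psi(X,X)$ we get $\Phi(W)\le R|W|$. Hence $|W|\le\rho$ and $R|W|\le M/16$.

As $\Psi(X,Y)>M/2$, it follows that $|X|<r/2$, and that $z>w$ at both $X$ and $Y$. At these points $w<t$, and hence $z<t$. So $X$ and $Y$ are interior points near which both functions are solutions.

Denote
$$p=D\Phi(W),\qquad p'=p+8MX/r^2,\qquad a=9M/r^2,$$
$$b=\|D^2\Phi(W)\|=q(q-1)\frac R\rho\Big(\frac{|W|}{\rho}\Big)^{\Lambda}.$$
Since $w$ is $R$-Lipschitz, $|p|\le R$. By the theorem on sums [13, Theorem 3.2], there exist $(p',S)\in\overline J^{2,+}z(X)$ and $(p,S')\in\overline J^{2,-}w(Y)$ such that
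$$S(\xi,\xi)-S'(\zeta,\zeta)\le b|\xi-\zeta|^2+a(|\xi|^2+|\zeta|^2)\qquad\text{for all }\xi,\zeta.\tag{2.6}$$

Taking $\zeta=0$ and using the equation for $z$, we get $N(a+b)\ge1$. Since $a\le9/C_0^2$, this gives $b\ge1/(2N)$. Consequently
$$(|W|/\rho)^\Lambda\ge\frac{M}{32Nq^2R^2}\ge\frac{e^{-\Lambda}}{32Nq^2},$$
and so $|W|\ge\rho/4$ if $\Lambda_0$ is large. From $b=(q-1)|p|/|W|$ we now obtain
$$b\le\frac{64qR^2}{M},\qquad |p|\ge\frac{bM}{64qR}.$$
As $|p'-p|\le4M/r$, it follows that
$$\frac{|p'-p|}{|p|}\le\frac{512}{C_0b},\qquad a\le\frac{1152}{C_0^2b}.\tag{2.7}$$

Let $s=1/(4Nb)\le1/2$. If $C_0$ is large, (2.7) shows that $p'\ne0$, that the unit vectors along $p$ and $p'$ differ by at most $s$, and that $4na<s$. Choose orthonormal bases $\xi_j$ of $(p')^\perp$ and $\zeta_j$ of $p^\perp$ with $|\xi_j-\zeta_j|\le s$. The equations for $z$ and $w$ give
$$\sum_jS(\xi_j,\xi_j)\ge1\ge\sum_jS'(\zeta_j,\zeta_j).$$
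Apply (2.6) with $\xi=(1+s)\xi_j$ and $\zeta=\zeta_j$, and sum over $j$. We find
$$2s<(1+s)^2-1\le4nbs^2+4na<2s,$$
a contradiction. $\square$

### 2.4. Perturbation of a convex solution

Let $d>0$ be small, depending only on $n$, and put
$$h=d^{14},\qquad \omega=e^{-1/d}.$$
A *model at scale $d$* is an entire convex solution $v$ such that
$$v(P)=0\ \text{ and }\ |Dv(P)|\le h\ \text{ for some }P\in B_1,\qquad T:=\{|x|<1,\ v<4h\}\subset B_2.\tag{2.8}$$
For example, $\eta$ is a model. By convexity, a model satisfies $v\ge-h|X-P|$ and $v\le|Dv||X-P|$. Together with the bound on $D^2v$, this gives
$$v/4\le|Dv|\le C\sqrt h\qquad\text{in }B_3\cap\{v<5h\}.\tag{2.9}$$

A *perturbation* of $v$ is a Lipschitz function $\psi$ on $\{v<4h\}$ such that

- $|\psi|\le h^4$, and $\psi=0$ for $|x|\ge3/4$;
- in $\{h/4<v<4h\}$, $\psi$ is smooth and $|D\psi|+|D^2\psi|\le h^4$.

Fix a cutoff function $\zeta$ supported in $(1/4,4)$ and equal to $1$ on $[1/2,2]$. Fix also a smooth, convex, radial function $\kappa$ with bounded Hessian, such that $\kappa=0$ in $B_3$ and $\kappa\ge10|X|$ outside $B_4$. Put
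$$\varphi=v+\zeta(v/h)\psi+h\kappa.\tag{2.10}$$
Then $|D^2(\varphi-v)|\le Ch$, $\varphi\ge-6h$, and $\varphi\to\infty$ at infinity. By Lemma 2.2, we may apply Lemma 2.3 with a constant $A=A(n)\ge1$, which is fixed from now on. We call the resulting function $z$ the solution *generated by* $v+\psi$.

**Lemma 2.5.** *Let $X_0=(x_0,y_0)$ satisfy $|x_0|<7/8$ and $v(X_0)<h/2$. Let $B$ be the ball of radius $d^4$ about $X_0$.*

*(i) We have $\inf_{B\cap T}\psi-\omega\le(z-v)(X_0)\le\sup_{B\cap T}\psi+\omega$. In particular (2.5) holds near $X_0$.*

*(ii) If $v+\psi$ is a solution in $B\cap T$ with gradient at most $d^{13/2}$, then $|z-v-\psi|(X_0)\le\omega$.*

*(iii) Let $e$ be a unit vector and $\omega^{1/4}\le\gamma\le1$. If $\partial_e(v+\psi)\ge\gamma$ in $B\cap T$, then $\partial_ez(X_0)\ge\gamma/(2A)$.*

*(iv) If $|x_0|\le3/4$ and $v(X_0)\le h/3$, then $|Dz-Dv|(X_0)\le Ch^2$.*

*Proof.* We use Lemma 2.4 with $R=d^{13/2}$ and $\Lambda=1/d$. For small $d$ we have $C\sqrt h\le R$ and $C_1R\Lambda^2<d^4/2$. The Lipschitz and oscillation bounds required below follow from (2.4) and (2.9). By (2.4) and (2.10),
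$$B\cap\{z<h\}=B\cap T\cap\{v+\psi<h\}.$$

This set lies between the sublevel sets at height $h$ of $v+\sup_{B\cap T}\psi$ and $v+\inf_{B\cap T}\psi$. Comparing $z$ with these two solutions, truncated at $h$, we get (i). For (ii), compare $z$ in both directions with $\min(v+\psi,h)$, extended by $h$ to $B\setminus T$.

For (iii), let
$$s=\sqrt\omega,\qquad t=h-\gamma s/A,\qquad w(X)=z(X+se)-\gamma s/A.$$
Suppose that $|X-X_0|\le d^4/2$ and $w(X)<t$. Then $(v+\psi)(X+se)<h$, and by (2.9) the segment from $X$ to $X+se$ lies in $B\cap T$. Hence $(v+\psi)(X)<h-\gamma s$. It follows that $\varphi(X)<h-\gamma s$, and then $z(X)<t$ by (2.4).

So Lemma 2.4 applies to $\min(z,t)$ and $w$. Since $z(X_0)<t$ by (i), it gives
$$z(X_0+se)-z(X_0)\ge\gamma s/A-\omega.$$
By (2.5), $\partial_ez(X_0)\ge\gamma/A-C\sqrt\omega\ge\gamma/(2A)$.

For (iv), note that $|z-v|\le2h^4$ and $|D^2(z-v)|\le C$ on the ball of radius $h^2$ about $X_0$. $\square$

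**Remark 2.1.** The proof uses only Lemma 2.3 and the form of $\varphi$ in $B$. So it also applies to $\varphi=\eta+\tau|x|^2$ for $0<\tau\le h^4$, with $v=\eta$ and $\psi=\tau|x|^2$.

## 3. Proof of Theorem 1.3

We set up the construction for general models, since these will be needed in Section 4.

A quantity is $O(\delta^\infty)$ if it is bounded by $C_q\delta^q$ for every $q$. The constants may depend on $n$, on the original function $f$, and on an order of differentiation. They will not depend on the indices $i$ and $i_0$ below, nor on the models.

We often use the following consequence of the interpolation inequalities. Suppose that a function is $O(\delta^\infty)$ on a ball whose radius is a fixed power of $\delta$, and that each of its derivatives is bounded there by some power of $1/\delta$. Then all its derivatives are $O(\delta^\infty)$ at the center.

### 3.1. Choice of scales

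For $\lambda\ge1$, the dilation $(u,g)\mapsto(\lambda^2u(X/\lambda),g(X/\lambda))$ preserves (1.1) and the set $\mathcal U$. Replacing $f$ by $\lambda^{-2}f(\lambda x)$, we may therefore assume that $f=|x|^2$ for $|x|\ge1/4$, and that $|Df|<1$ for $|x|\le1/4$.

Let
$$d_i=2^{-i},\qquad h_i=d_i^{14},\qquad \omega_i=e^{-1/d_i}.$$
With $C_\delta$ as in (1.3), the function $K(\mu)=\inf_\delta2C_\delta\mu^{-\delta}$ grows more slowly than any power of $1/\mu$ as $\mu\to0$. Hence we can choose $\mu_i>0$ with $\mu_i/\mu_{i+1}\to\infty$ so slowly that, for large $i$,
$$d_i^{1/4}\mu_i\le\mu_{i+1}\le\mu_i/2,\qquad K(\mu_i)\le d_i^{-1/2}.\tag{3.1}$$
Then
$$\mu_i=O(d_i^\infty),\qquad |\log\mu_i|\le Ci^2,\qquad \omega_{i-1}=O(\mu_i^\infty).\tag{3.2}$$

Let $i_0$ be large and $\tau=\mu_{i_0}$. From now on we write $f$ for $\tau f$. This does not increase the constants in (1.3), or the bounds for the derivatives of $f$. For $i\ge i_0$ denote
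$$F_i=\{|Df|\le\mu_i\},\qquad V_i(s)=\{x\in\mathbf R^k:\operatorname{dist}(x,F_i)<sd_i\}.$$
Thus $F_{i_0}=\{|x|\le1/2\}$ and $\bigcap F_i=Z$.

By (3.1), $|D^2f|\le d_i^{-1/2}\mu_i$ wherever $|Df|\le2\mu_i$. Integrating along segments starting in $F_i$, we get
$$|Df|\le2\mu_i,\qquad |D^2f|\le d_i^{-1/2}\mu_i\qquad\text{in }V_i(10).\tag{3.3}$$
In particular $V_i(10)\subset F_{i-1}$ for $i>i_0$.

A *cell of order $i$* is a component $U$ of $V_i(9)$. For each cell let $c$ be one of the values of $f$ on $U$. Two points of $U$ are joined by a chain of balls of radius $9d_i$ centered in $F_i$. In a shortest chain nonconsecutive balls are disjoint, so it has at most $Cd_i^{-k}$ members. By (3.3),
$$|f-c|\le Cd_i^{-k}\mu_i=O(d_i^\infty)\qquad\text{in }U.\tag{3.4}$$

### 3.2. The inductive step

We start from the ellipsoid
$$\Omega=\{\eta+\tau|x|^2<h_{i_0-1}\}$$
and the solution $u_{i_0-1}$ in $\Omega$ with boundary value $h_{i_0-1}$. By Huisken's theorem [23] and symmetry, it is smooth with nonzero gradient away from the origin.

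To a cell $U$ of order $i$ we attach a model $v$ at scale $d_i$, a function $z$, and the *core*
$$Q=\{X:\ x\in U\cap V_i(4),\ v(X)<h_i/8\}.$$
If $i>i_0$, the cell lies in a unique cell of order $i-1$, its *parent*. We denote the data of the parent by $v^-,z^-,Q^-$. For the single cell of order $i_0$ we put $v^-=\eta$, $z^-=u_{i_0-1}$ and $Q^-=\Omega$.

Fix a cell of order $i$, and omit the index $i$ from $d,h,\omega,\mu,V$. Put $\gamma=d^{1/2}\mu$. We require the model to satisfy two conditions.

**(a)** Either $v=v^-$, or $v^-=\eta$ and $|v-\eta|\le\omega$ in $B_3$.

**(b)** For each $x_0\in(U\cap V(8))\setminus F_{i+1}$ there is a unit vector $e\in\mathbf R^k$ such that $\partial_ev\ge0$ and $\partial_ef\ge\gamma$ wherever $|x-x_0|<d^3$.

For $s=2,4,6$, let $\chi_s(x)$ be a cutoff function with compact support in $U\cap V(s+1)$, equal to $1$ on $U\cap V(s)$, and with $|D^l\chi_s|\le C_ld^{-l}$. Put
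$$\psi=\chi_6\big[f-c+(1-\chi_2)(z^--v-f)\big].\tag{3.5}$$
Over $U\cap V(6)$ we then have
$$c+v+\psi=\chi_2(v+f)+(1-\chi_2)z^-.\tag{3.6}$$
We define $z$ so that $z-c$ is the solution generated by $v+\psi$.

Finally, let $\zeta_1$ be a fixed cutoff function equal to $1$ on $(-\infty,1/8]$ and to $0$ on $[1/4,\infty)$, and put
$$\beta=\chi_4(x)\zeta_1(v/h),\qquad w=z^-+\beta(z-z^-).$$
By (a), $\operatorname{supp}\beta$ is a compact subset of $Q^-$. Also $w=z$ in $Q$.

**Lemma 3.1.** *Let $i_0$ be large, and let (a) and (b) hold for a cell and all its ancestors. Then $\psi$ is a perturbation of $v$. The function $w$ is admissible in $Q^-$, and is smooth away from its critical points. For every $l$,*
$$w-z^-=O(d^\infty),\qquad D^l(g[w]-g_0)=O(d^\infty),\qquad z-v-c=O(d^\infty)\ \text{ in }Q.\tag{3.7}$$
*Every critical point of $w$ in $\operatorname{supp}\beta$ satisfies $x\in F_{i+1}$ and $v<2^{-20}h$.*

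*Proof.* We argue by induction on the order. All points considered have $x\in U$.

*Step 1. Estimates for the parent.* Let $X\in B_3$ with $v(X)<5h$. By (a), $v^-(X)<6h<h_{i-1}/3$, so Lemma 2.5 applies to $z^-$ at $X$.

If $i>i_0$, then $x\in F_{i-1}$. So within distance $d_{i-1}^4=16d^4$ of $X$, the perturbation of the parent equals $f$ up to its constant. By Lemma 2.5(i), (3.2), (3.3) and (a),
$$|z^--v-f|(X)\le Cd^4\mu.\tag{3.8}$$
If $x_0$ and $e$ are as in (b), then $\partial_ev^-\ge0$ on the same set, since $v^-$ is $v$ or $\eta$. Hence by Lemma 2.5(iii),
$$\partial_ez^-(X)\ge\gamma/(2A)\qquad\text{if }|x-x_0|<d^3/2.\tag{3.9}$$

If $i=i_0$, Remark 2.1 gives (3.8) and (3.9) for $|x|\ge1/3$, which includes the support of $1-\chi_2$. For the remaining $x$ it gives $|z^--v-f|\le C\mu$.

In all cases $z^--v-c=O(d^\infty)$, by (3.4). Where $v>h/32$, both $|Dv|$ and $|Dz^-|$ are at least $h/C$, by (2.9) and Lemma 2.5(iv). By (2.2) and (2.5), their higher derivatives are bounded there by powers of $1/d$. Interpolation shows that all derivatives of $z^--v-c$ are $O(d^\infty)$ in $\{h/16\le v\le4h\}$ over $V(8)$. The same holds for $f-c$.

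Thus $\psi$ is a perturbation of $v$, and $\psi=O(d^\infty)$.

*Step 2. The region $h/16\le v\le h/4$.* By Lemma 2.5(i), $z-v-c=O(d^\infty)$ in $\{v<h/2\}$. This gives the first and third estimates in (3.7). By Lemma 2.5(iv) and (2.9),
$$|Dz|\ge h/C\qquad\text{where }2^{-20}h\le v\le h/3.\tag{3.10}$$
As in Step 1, all derivatives of $z-v-c$ are $O(d^\infty)$ in the present region, over $V(8)$. Hence so are those of $w-v-c$. Since $\mathcal L[v]=1$ and $|Dv|\ge h/C$, we conclude that $w$ is smooth here, $Dw\ne0$, and $D^l(g[w]-g_0)=O(d^\infty)$.

*Step 3. Monotonicity of $z$.* Let $v(X_0)<h/2$ and $x_0\in V(11/2)\setminus F_{i+1}$, and take $e$ from (b). By (3.6), (3.8) and (3.9), at points of $T$ within distance $d^4$ of $X_0$ we have
$$\begin{aligned}\partial_e(v+\psi)&=\chi_2\,\partial_e(v+f)+(1-\chi_2)\,\partial_ez^--(z^--v-f)\,\partial_e\chi_2\\&\ge\frac{\gamma}{2A}-Cd^3\mu\ \ge\ \frac\gamma{4A}.\end{aligned}$$
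Lemma 2.5(iii) gives
$$\partial_ez(X_0)\ge\gamma/(8A^2).\tag{3.11}$$
The constants do not deteriorate with $i$, because (3.8) and (3.9) were derived directly from $f$.

*Step 4. The region $v<h/8$.* Over $V(4)$ we have $w=z$, which is a solution. By (3.10) and (3.11), its critical points lie where asserted.

It remains to consider the collar $V(5)\setminus V(4)$. Over $V(6)\setminus V(3)$ we have $c+v+\psi=z^-$. This is a solution, with gradient at most $C\sqrt{h_{i-1}}\le d^{13/2}$. By Lemma 2.5(ii),
$$|z-z^-|\le\omega=O(\mu^\infty)\qquad\text{in }\{v<h/2\}\text{ over }V(11/2)\setminus V(7/2).$$
In this set both gradients are at least $\gamma/C$, by (3.9) and (3.11). By (2.5), the higher derivatives of $z$ and $z^-$ are bounded by powers of $1/\mu$. Hence all derivatives of $w-z^-=\chi_4(z-z^-)$ are $O(\mu^\infty)$ in the collar.

Since $\mathcal L[z^-]=1$, it follows that $w$ is smooth there, $\partial_ew>0$, and $D^l(g[w]-g_0)=O(\mu^\infty)$. $\square$

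### 3.3. Passage to the limit

Suppose that $u_{i-1}$ is admissible and equals $z^-$ in each core $Q^-$ of order $i-1$. For each cell of order $i$, replace $u_{i-1}$ by $w$ on $\operatorname{supp}\beta$. These supports are disjoint. We obtain an admissible function $u_i$ which equals $z$ in each core of order $i$.

By Lemma 3.1, (a), and the identity $h_{i+1}/8=2^{-17}h_i$, induction gives
$$\text{every critical point of }u_i\text{ lies in a core of order }i+1.\tag{3.12}$$

By (3.7), $u_i$ converges uniformly to a function $u$, and $g[u_i]$ converges in every $C^l$ norm to a metric $g$. If $i_0$ is large, then $g\in\mathcal U$. By Lemma 2.1 and the stability of viscosity solutions, $u$ solves (1.1).

*Proof of Theorem 1.3.* Take $v=\eta$ for every cell. Condition (a) is trivial. By (3.1) and (3.3), condition (b) holds for every unit vector $e$ with
$$e\cdot Df(x_0)\ge2d_i^{1/4}|Df(x_0)|.\tag{3.13}$$
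All steps preserve rotational symmetry in $y$.

The supports of the functions $\beta$ shrink to $Z\times\{0\}$. Near any other point $u=u_i$ for large $i$, so (i) follows from (3.12).

Let $P=(p,0)\in Z\times\{0\}$. For every $i\ge i_0$, the ball of radius $\sqrt{h_i}/2=d_i^7/2$ about $P$ lies in a core of order $i$. By (3.4) and (3.7), $u-\eta-f(p)=O(d_i^\infty)$ on this ball. This proves (ii).

Finally let $x\notin Z$ be close to $Z$, and let $i$ be the largest index with $x\in\overline{V_i(5)}$. Then $x\notin F_{i+1}$, and $u=u_i$ near $(x,0)$. By Steps 3 and 4, $\partial_eu(x,0)>0$ for every $e$ satisfying (3.13) at $x$. So the angle in (iii) is $O(d_i^{1/4})$. Since $i\to\infty$ as $x\to Z$, this proves (iii). $\square$

## 4. Proof of Theorems 1.1 and 1.2

We choose $f$ with a sequence of isolated critical points $p_j\to0$. Near $p_j$ we replace the model $\eta$, at a late stage of the construction, by a very small copy of a given solution. We then stop the construction near $p_j$ after finitely many further steps.

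### 4.1. The function $f$

Let $\sigma$ be a smooth function on $\mathbf R$ such that $\sigma(t)=0$ for $t\le0$, $\sigma(t)=e^{-1/t}$ for small $t>0$, $\sigma'>0$ in $(0,1)$, and $\sigma(t)+\sigma(1-t)=1$. For $\xi\in\mathbf R^k$ put
$$\Gamma_1(\xi)=\xi_1\sigma(2|\xi|),\qquad \Gamma_2(\xi)=\xi_1\sigma(4|\xi|-2)+\sigma(4|\xi|)-1.$$
Both functions equal $\xi_1$ for $|\xi|\ge3/4$. The only critical point of $\Gamma_1$ is $0$. The critical set of $\Gamma_2$ is $\{0\}\cup\{1/4\le|\xi|\le1/2\}$.

Both satisfy (1.3). Indeed, at a small distance $s>0$ from a component of the critical set, the gradient is at least $e^{-a/s}$ and the Hessian is at most $Cs^{-4}e^{-a/s}$, with the same $a>0$.

Let $G_0$ be smooth and positive on $\mathbf R^k\setminus\{0\}$, homogeneous of degree one, and equal to $x_1$ in the cone $\{x_1>|x|/2\}$. For $j\ge1$ let $p_j=2^{-j}e_1$ and $\rho_j=2^{-j}/10$. In the disjoint balls $\{|x-p_j|<\rho_j\}$ put
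$$G(x)=2^{-j}+\rho_j\,\Gamma\big((x-p_j)/\rho_j\big),$$
and put $G=G_0$ elsewhere. We say that $p_j$ is of the *first kind* if $\Gamma=\Gamma_1$, and of the *second kind* if $\Gamma=\Gamma_2$. For Theorem 1.1 we take all $p_j$ of the first kind. For Theorem 1.2 we let the two kinds alternate.

The function $G$ is comparable to $|x|$, and
$$|D^lG|\le C_l|x|^{1-l},\qquad |D^2G|\le C_\delta|x|^{-1}|DG|^{1-\delta}.$$
Let $f=e^{-1/G}$ for $|x|\le1$. Then $f$ is smooth and flat at the origin, and
$$|Df|=fG^{-2}|DG|,\qquad |D^2f|\le C_\delta f|x|^{-4}|DG|^{1-\delta}.$$
So (1.3) holds. On $1\le|x|\le2$ we join $e^{-1/G}$ to the larger function $|x|^2$ by a monotone radial cutoff. This keeps the radial derivative positive.

Now normalize $f$ and fix $i_0$ as in Section 3, keeping the names $p_j$ for the rescaled points. There are disjoint closed balls $D_j$ centered at $p_j$, each containing no other critical point of $f$, with the following properties.

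- If $p_j$ is of the first kind, then for some $a_j>0$ we have in $D_j$
$$\partial_1f\ge a_j|x-p_j|\,|Df|,\qquad |Df|\le e^{-a_j/|x-p_j|}.\tag{4.1}$$
- If $p_j$ is of the second kind, then $f$ is an increasing function of $|x-p_j|$ in $D_j$.

### 4.2. The models

Denote $P_j=(p_j,0)$. To each point of the first kind we assign a noncompact $v_j\in\mathcal S_k$ with $v_j(0)=0$. The set of these solutions is separable under locally uniform convergence. So we can arrange that each of them is the limit of a subsequence of the $v_j$.

For compact solutions we use one result of Bamler and Lai [3, Theorems 1.2–1.4], together with the uniqueness of the blow-down [10]: *after a rigid motion and the addition of a constant, a compact $v\in\mathcal S_k$ satisfies $v\ge v(0)=0$, is even in each of $x_1,\dots,x_k$, and has $\varepsilon^2v(X/\varepsilon)\to\eta$.* This result is not needed for Theorem 1.1.

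To the points of the second kind we assign solutions $v_j$ normalized in this way, again so that every such solution is a subsequential limit.

**Lemma 4.1.** *Fix $j$. Along a sequence $\varepsilon\to0$ there are orthogonal maps $O=O(\varepsilon)$ such that*
$$\tilde v(X)=\varepsilon^2v_j\big(O(X-P_j)/\varepsilon\big)$$
*converges to $\eta$ locally uniformly and has the following property. If $p_j$ is of the first kind, then $\partial_1\tilde v\ge0$. If $p_j$ is of the second kind, then $(x-p_j)_a\,\partial_a\tilde v\ge0$ for $a=1,\dots,k$.*

*Proof.* In the second case take $O=I$, and use evenness and convexity.

In the first case the sublevel sets of $v_j$ contain a ray. By convexity, $\partial_ev_j\ge0$ everywhere for some unit vector $e$. Choose $O$ as in the definition of $\mathcal S_k$. Along a subsequence, $O^{-1}e$ converges to a direction in which $\eta$ is everywhere nondecreasing. Such a direction lies in $\mathbf R^k\times\{0\}$. Composing $O$ with a fixed orthogonal map of $\mathbf R^k$, and with rotations tending to the identity, we arrange that $O^{-1}e=e_1$. $\square$

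**Lemma 4.2.** *There is an index $i_j>i_0+j$, independent of $\varepsilon$, such that every cell of order $i\ge i_j$ which meets $D_j$ lies in $D_j$ and satisfies (b) with $v=\tilde v$.*

*Proof.* For large $i$ we have $|Df|>2\mu_i$ on $\partial D_j$, so by (3.3) no cell of order $i$ meets $\partial D_j$. Let $x_0$ be as in (b). Then $|Df(x_0)|>\mu_{i+1}\ge d_i^{1/4}\mu_i$.

For a point of the first kind, (4.1) and (3.2) give $|x_0-p_j|\ge a_j/(Ci^2)$. Hence $\partial_1f(x_0)\ge2d_i^{1/2}\mu_i$ for large $i$. By (3.3), condition (b) holds with $e=e_1$.

For a point of the second kind, choose $e=\pm e_a$ with $\partial_ef(x_0)\ge\mu_{i+1}/\sqrt k$. By (3.3), $\partial_ef\ge d_i^{1/2}\mu_i$ for $|x-x_0|<d_i^3$. Since $f$ is radially increasing about $p_j$, we have $e\cdot(x-p_j)>0$ there. So $\partial_e\tilde v\ge0$ by Lemma 4.1. $\square$

### 4.3. Completion of the proof

*Step 1. Insertion of the models.* For each $j$ take $\varepsilon=\varepsilon_j<1/j$ from Lemma 4.1, and write $\tilde v_j$ and $O_j$ for the corresponding function and map. Let $i_j'$ be the largest $i$ with
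$$h_i\ge\varepsilon_j\big(1+|Dv_j(0)|\big).\tag{4.2}$$
We take $\varepsilon_j$ so small that $i_j'>i_j$, and that $|\tilde v_j-\eta|\le\omega_{i_j}$ in $B_3$.

For $i_j\le i\le i_j'$, the function $\tilde v_j$ is a model at scale $d_i$. Indeed, $\tilde v_j(P_j)=0$, and $|D\tilde v_j(P_j)|\le h_i$ by (4.2). The convex set $\{|x|<1,\ \tilde v_j<4h_i\}$ contains $P_j$ and misses $\{|y|=1\}$, so it lies in $B_2$.

We now run the construction of Section 3 with the following choices.

- Cells in $D_j$ of order $i_j\le i\le i_j'$ receive the model $\tilde v_j$.
- Cells in $D_j$ of order greater than $i_j'$ are discarded.
- All other cells receive the model $\eta$.

Then (a) and (b) hold for every cell which is used.

*Step 2. The last cells.* Let $p_j$ be of the first kind. For the cells in $D_j$ of order $i=i_j'$ we make one change: in (3.5) we replace $f$ by $f+\mu_i^2x_1$. The sets $F_i$ and $V_i(s)$ are not changed. Estimates (3.4) and (3.8) remain true, and so does (b) with $e=e_1$. Hence Lemma 3.1 still holds.

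Over $U\cap V_i(2)$ we now have $\partial_1(v+\psi)\ge\mu_i^2\ge\omega_i^{1/4}$. By Lemma 2.5(iii), $\partial_1z>0$ also at the points of the core with $x\in F_{i+1}$. So $w$ has no critical point in $\operatorname{supp}\beta$.

Consequently (3.12) continues to hold, except for critical points left in the last cells at points of the second kind. The estimates (3.7) are uniform in the models. As in §3.3 we obtain a metric $g\in\mathcal U$ and a solution $u$ of (1.1). The origin lies in a core of every order, with model $\eta$. Hence $g=g_0$ at the origin, and $u(0)=0$.

*Step 3. The limit flows.* Consider the core of order $i=i_j'$ which contains $P_j$. In it $u=z$, so by (3.4) and (3.7),
$$u=f(p_j)+\tilde v_j+O(d_i^\infty).$$
By the maximality in (4.2), $h_i=d_i^{14}$ is comparable to $\varepsilon_j$, with constants depending on $v_j$. So for fixed $j$ the error is $o(\varepsilon_j^2)$ as $\varepsilon_j\to0$. Moreover, for small $\varepsilon_j$ the core contains the ball of radius $j\varepsilon_j$ about $P_j$, because $\tilde v_j=O(\varepsilon_j^2)$ on this ball.

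We may therefore choose $\varepsilon_j$ in Step 1 so small that
$$\Big|\varepsilon_j^{-2}\big(u(P_j+\varepsilon_jX)-f(p_j)\big)-v_j(O_jX)\Big|\le\frac1j\qquad\text{for }|X|\le j.\tag{4.3}$$

Let $v$ be any of the normalized solutions of §4.2, noncompact in the case of Theorem 1.1. Along a subsequence, $v_j\to v$ and $O_j\to O$. Since $P_j\to0$, (4.3) shows that $v\circ O$ is a limit flow at the origin. Translations of $v$ and additive constants are absorbed in the choice of base points and constants. This proves Theorem 1.2.

*Step 4. Smoothness.* Suppose that all $p_j$ are of the first kind. Then $Z=\{0\}\cup\{p_j\}$. The construction stops in each $D_j$ after finitely many steps, and $i_j\to\infty$. So the supports of the functions $\beta$ of order $i$ shrink to the origin as $i\to\infty$.

By (3.12), $u$ is smooth with $Du\ne0$ in $\overline\Omega\setminus\{0\}$. Hence the origin is its only minimum point. The hypersurfaces $\{u=-t\}$, $t<0$, form a smooth mean convex flow which shrinks to the origin. With Step 3, this proves Theorem 1.1. $\square$

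## 5. Further consequences for mean convex flows

*Proof of Corollary 1.2(i).* We apply Theorem 1.3 with $k=2$. Let $\rho$ be the Green function of $\mathbf R^2\setminus Z$ with pole at infinity, extended by zero to $Z$. By the Riemann mapping theorem, $\rho$ is continuous, and outside $Z$ it is smooth and positive with $D\rho\ne0$.

Choose a smooth nondecreasing function $b$ on $\mathbf R$, with $b(t)=0$ for $t\le0$ and $0<b(t)\le1$ for $t>0$. We take it so small that, wherever $0<\rho\le1$,
$$b(\rho)\le\operatorname{dist}(x,Z),\qquad b(\rho)\le|D\rho|,\qquad b(\rho)|D^l\rho|\le1\quad\text{for }1\le l\le1/\rho.$$
This is possible because the sets $\{t\le\rho\le1\}$, $t>0$, are compact and disjoint from $Z$. Put
$$f(x)=\int_0^{\rho(x)}e^{-1/b(t)}\,dt.$$
Near $Z$, writing $b=b(\rho)$, we have
$$|D^lf|\le C_lb^{-C_l}e^{-1/b},\qquad |Df|\ge b\,e^{-1/b}.$$
So $f$ is smooth, satisfies (1.3), and has critical set $Z$. For large $|x|$ we have $x\cdot Df>0$ and $f<|x|^2$. There we join $f$ to $|x|^2$ as in §4.1.

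The solution given by Theorem 1.3 vanishes on its critical set $Z\times\{0\}$, and is therefore positive elsewhere. Thus $M_t$ is smooth for $t<0$, and converges to $Z\times\{0\}$ in the Hausdorff distance as $t\to0$.

Let $Z$ be an arc of infinite length, and suppose that the intrinsic diameters are bounded along a sequence $t_j\to0$. Choose two points of $M_{t_j}$ converging to the endpoints of the arc, and join them in $M_{t_j}$ by curves of bounded length. A subsequence converges to a rectifiable curve in $Z\times\{0\}$ joining the endpoints. This curve covers the arc, a contradiction. $\square$

*Proof of Corollary 1.2(ii).* Again let $k=2$. In polar coordinates $(r,\theta)$ put $s=1/(r-1)$ and $\vartheta=\theta-s$. Define
$$f=0\ \text{ for }r\le1,\qquad f=e^E,\quad E=-s+a(r)\sin\vartheta\ \text{ for }r>1.$$
Here $a$ is smooth, $a=2$ for $r\le1.1$, $a=0$ for $r\ge1.2$, and $|a'|<25$. For large $r$ we join $f$ to $|x|^2$ as before.

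Wherever $\partial_\theta E=0$ we have $\partial_rE=s^2+a'\sin\vartheta>0$. So $Z$ is the closed unit disc. Near its boundary
$$\partial_rE=s^2(1+2\cos\vartheta),\qquad \partial_\theta E=2\cos\vartheta.$$
Hence $|Df|\ge f/C$ and $|D^2f|\le Cs^4f$ there, and (1.3) holds.

As in part (i), the flow given by Theorem 1.3 is smooth until it collapses onto $Z\times\{0\}$. By (2.1) its points move in the direction $-Du$. By symmetry, a point in the plane $\{y=0\}$ stays in that plane.

Consider the spiral strip $\{-\pi<\vartheta<0\}$. As $r\to1$, the direction of $D\vartheta$ tends to $\partial_r$. The direction of $Df$ tends to $\partial_r$ on the edge $\vartheta=0$, and to $-\partial_r$ on the edge $\vartheta=-\pi$. By Theorem 1.3(iii), near $Z$ the vector $-Du$ points into the strip along both edges.

A point of the strip at which $u$ is small therefore stays in the strip. Along its trajectory $r\to1$ as $t\to0$, and so $\theta=\vartheta+s\to\infty$. The trajectory accumulates on the whole unit circle. $\square$

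The proof of Theorem 1.1 also shows that there is no general upper bound for the blow-up rate at an isolated type II singularity.

**Corollary 5.1.** *Let $\Phi$ be any continuous function on $(-\infty,0)$. The flow in Theorem 1.1 can be chosen with extinction time $0$ and $\max_{M_{t_j}}H\ge\Phi(t_j)$ for a sequence $t_j\to0$.*

*Proof.* Let $t_j=-u(P_j)$. The metric is Euclidean near $P_j$. By (4.2) and Lemma 2.5(iv), $|Du(P_j)|\le2h_{i_j'}$. Fix $j$ and let $\varepsilon_j\to0$. Then $t_j\to-f(p_j)<0$, while $H(P_j)=1/|Du(P_j)|\to\infty$. So it suffices to take each $\varepsilon_j$ small enough. $\square$

The ellipsoids in our examples are very thin, so there is no conflict with Huisken's theorem [24] on hypersurfaces which are sufficiently convex relative to the ambient curvature.

We close with two questions. The first is whether Wang's expectation of rotational symmetry at isolated singularities is correct for real analytic metrics, and in particular in Euclidean space. Our examples depend on functions which vanish to infinite order, and give no evidence against it. The second is whether, for a smooth metric, a limit flow other than a sphere, a cylinder, or a bowl times a Euclidean factor can occur only at a singularity which is degenerate to infinite order.
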